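\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Af{{\mathbb A}_{\rm fin}}
\def\OO{{\mathcal O}}
\def\Loj{{\mathcal L}}
\def\Tr{\operatorname{Tr}}
\def\SU{\operatorname{SU}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}

\begin{document}
\title[The \L ojasiewicz Exponent]
{The \L ojasiewicz Exponent Is Not a Topological Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct pairs of isolated complex hypersurface singularities that have the same
embedded topological type and whose \L ojasiewicz exponents have an arbitrarily large ratio.
This answers a question going back to Teissier. The two singularities are weighted
homogeneous and have the same multiplicity, which may be any integer $m\ge2$.
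Their weights come from multiplicative relations among cotangents.
\end{abstract}

\maketitle

\section{Introduction}

This article constructs topologically equivalent singularities by solving a
multiplicative problem for their weights. The solutions are flexible enough that
one singularity can have a weight far smaller than every weight of the other.

Let $f:(\C^n,0)\to(\C,0)$ have an isolated critical point. Its
{\it \L ojasiewicz exponent\/} $\Loj(f)$ is the least $\vartheta$ such that
$|\nabla f(z)|\ge c|z|^{\vartheta}$ near $0$ for some $c>0$.
Two germs $f$ and $g$ have the same {\it topological type\/} if a germ of a
homeomorphism of $(\C^n,0)$ carries $f^{-1}(0)$ to $g^{-1}(0)$.
The integer $\lfloor\Loj(f)\rfloor+1$ is the degree of $C^0$-sufficiency of $f$,
the least order of a jet that determines $f$ topologically \cite{CL}, \cite{Te}.
The following question goes back to Teissier \cite{Te}; see also \cite{KOP}.
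\smallskip

\noindent
{\bf Question.\/}
{\it Does the topological type of an isolated hypersurface singularity determine its
\L ojasiewicz exponent?}
\smallskip

Teissier showed that it does for plane curves \cite{Te}.
Krasi\'nski, Oleksik and P\l oski \cite{KOP} obtained a positive answer for weighted
homogeneous polynomials in three variables, where the weights are topological
invariants by a theorem of Saeki \cite{Sae}. Brzostowski \cite{Br} expressed $\Loj(f)$
in terms of the weights in any number of variables.

The closest earlier result in the negative direction is the counterexample of
OpenAI \cite{OA} to Zariski's multiplicity conjecture: two isolated singularities of
the same topological type, of multiplicities two and three. Our proof does not depend
on it. In our examples the multiplicities are equal and as large as we please.

We answer the Question negatively, and we show that the topological type does not
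determine $\Loj(f)$ even up to a constant factor.
{\it For every $m\ge2$, every $C>1$, and every sufficiently large $n$, there are weighted
homogeneous isolated singularities $f$ and $g$ in $n$ variables, both of
multiplicity~$m$, that have the same topological type and satisfy
$\Loj(f)>C\Loj(g)$.} This is Theorem~\ref{main2}.

Section~4 explains the method on the triple angle formula.
Section~5 produces polynomials whose spectra agree modulo~$2$, so that their Seifert forms
are isomorphic over~$\R$. Section~6 passes from $\R$ to $\Z$ by means of
Thom-Sebastiani powers and strong approximation.

\section{Background}

We follow \cite{Mi} for the topology of singularities, and write $e(z)=\exp(2\pi iz)$.
A germ $f$ in $n$ variables has a Milnor lattice $H_f$, with monodromy $h$, intersection
form $S$, and unimodular Seifert form $L$. Both forms are $h$-invariant, and
$S(x,y)=\pm L((1-h)x,y)$, with a sign that depends only on~$n$.
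We write $f\oplus g$ for the sum of $f$ and $g$ in disjoint sets of variables. Then
$H_{f\oplus g}=H_f\otimes H_g$. The monodromy is the tensor product of the monodromies, and
the Seifert form is the tensor product of the Seifert forms up to a sign that depends
only on the numbers of variables \cite{Sak}.

\begin{thm}\label{DK}
{\rm (\cite{Du}, \cite{Ka})}
Two isolated singularities in $n\ge4$ variables whose Seifert forms are isomorphic
over $\Z$ have isotopic links, and hence the same topological type.
\end{thm}

A polynomial is {\it weighted homogeneous\/} with weights $q_1,\dots,q_n\in\Q\cap(0,\frac12]$
if each of its monomials has degree~$1$ when $z_i$ has degree~$q_i$.
We always assume that the critical point is isolated. Set
$$
\varphi_q(\lambda)=\frac{e(\lambda q/2)-e(\lambda/2)}{1-e(\lambda q/2)}.
$$
The {\it spectrum\/} of $f$ is the finite multiset of rational numbers $\alpha$ defined by
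\begin{equation}\label{spec}
\sigma_f(\lambda):=\sum_\alpha e(\lambda\alpha/2)=\prod_{i=1}^n\varphi_{q_i}(\lambda).
\end{equation}
Thus $\sigma_{f\oplus g}=\sigma_f\sigma_g$, and two spectra agree modulo~$2$ exactly when
$\sigma_f(\ell)=\sigma_g(\ell)$ for all $\ell\in\Z$. If $d$ is a common denominator of the weights,
then $h^d=1$.

\begin{thm}\label{Steen}
{\rm (\cite{St}, see also \cite{Ne})}
The eigenvalues of $h$ are the numbers $e(\alpha)$. On the eigenspace of $\zeta\ne1$,
the two indices of inertia of the hermitian form induced by $S$ count the spectral numbers
$\alpha$ with $e(\alpha)=\zeta$ for which $\lfloor\alpha\rfloor$ is even and odd.
Which count is the positive index depends only on $n$ and $\zeta$.
\end{thm}

\begin{df}
A {\sl chain\/} is a polynomial
$$
z_0^{k_0}z_1+z_1^{k_1}z_2+\dots+z_{t-1}^{k_{t-1}}z_t+z_t^{k_t},\qquad t\ge0,\ k_i\ge2.
$$
Its weights satisfy $q_{i+1}=1-k_iq_i$ and $q_t=1/k_t$. We call $q_0$ its {\sl leading weight.\/}
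Its {\sl tail\/} is the chain in $z_1,\dots,z_t$ obtained by omitting the first monomial;
the tail is empty when $t=0$.
\end{df}

Chains, and therefore $\oplus$-sums of chains, have isolated critical points.
Hertling and Mase proved Orlik's conjecture for these sums. We use the following consequence.

\begin{thm}\label{HM}
{\rm (\cite{HM})}
If $f$ is a sum of chains, then the characteristic polynomial of $h$ determines the
$\Z[h]$-module $H_f$ up to isomorphism.
\end{thm}

We need two easy cases of the formula for $\Loj(f)$ in \cite{KOP} and \cite{Br}.

\begin{lm}\label{loj}
If all weights of $f$ are at least $q$, then $\Loj(f)\le 1/q-1$.
If $f$ is a sum of chains, one of which has leading weight $q$, then $\Loj(f)\ge1/q-1$.
\end{lm}

\begin{proof}
Write a small $z\neq0$ as $(\tau^{q_i}w_i)$ with $|w|=1$ and $0<\tau\le1$. In the first case
$|z|\le\tau^q$ and $|\nabla f(z)|\ge\tau^{1-q}\min_{|w|=1}|\nabla f(w)|$, which gives the bound.

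In the second case we may assume that $f$ is a single chain with $t\ge1$.
The $t$ equations $\partial_1f=\dots=\partial_tf=0$ have a solution $w\ne0$ in $\C^{t+1}$.
Then $\partial_0f(w)=k_0w_0^{k_0-1}w_1\ne0$, so $w_0\ne0$. Along the curve $z=(\tau^{q_i}w_i)$ we have
$|z|\ge\tau^q|w_0|$ and $|\nabla f(z)|=\tau^{1-q}|\partial_0f(w)|$.
\end{proof}

\section{Cotangent Products and Chains}

The factors in equation~(\ref{spec}) take simple values at the integers. Put
$$
\kappa(z)=\frac{1+e(z/2)}{1-e(z/2)}=i\cot\frac{\pi z}{2}.
$$
Then
\begin{equation}\label{values}
\varphi_q(\ell)=
\begin{cases}
\kappa(\ell q) & \text{if $\ell$ is odd and $\ell q\notin\Z$,}\\
-1 & \text{if $\ell$ is even and $\ell q/2\notin\Z$,}\\
(1-q)/q & \text{if $\ell$ is even and $\ell q/2\in\Z$.}
\end{cases}
\end{equation}
All of these values are finite and nonzero. Blanl\oe il and Saeki \cite{BS} used the
cotangent products to study cobordism of algebraic knots.
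For an odd integer $a\ge3$, the spectrum of $z^a$ is $\{1/a,\dots,(a-1)/a\}$, and so
\begin{equation}\label{kill}
\sigma_{z^a}(\ell)=0\quad\text{for every odd multiple $\ell$ of $a$.}
\end{equation}

We will find relations among weights without asking whether the weights belong to a
polynomial. The next lemma then supplies the polynomials. The additional weights it
introduces have a lower bound that is independent of the given weight.

\begin{lm}\label{chain}
Let $m,M\ge2$ be integers and set $\delta=(4mM)^{-4}$.
Every $q\in\Z[1/M]$ with $0<q<1/(2m)$ is the leading weight of a chain whose other
weights lie in $\Z[1/M]\cap[\delta,1/m]$.
\end{lm}

\begin{proof}
We repeatedly choose an exponent $k_i$ and replace the current weight $q$ by $1-k_iq$.
Such a step never increases the denominator. We stop if $1/q$ is an integer.
Otherwise let $k=\lfloor1/q\rfloor\ge2m$, and distinguish two cases.

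Suppose that $k<4mM$. Write $q=1/k-\xi$ with $0<\xi<1/(k(k+1))$.
As long as $\xi<k^{-5}$, use the exponent $k-1$ twice. This produces the weights
$$
\frac1k+(k-1)\xi\quad\text{and}\quad\frac1k-(k-1)^2\xi,
$$
which lie between $1/(k+1)$ and $2/k\le1/m$, and it multiplies $\xi$ by $(k-1)^2$.
Once $\xi\ge k^{-5}$, use the exponent $k$. The new weight $k\xi$ lies in
$[k^{-4},1/(k+1))$, so it is at least $\delta$, and $\lfloor1/q\rfloor$ has increased.

Suppose that $k\ge4mM$. Then $Mq\le1/(4m)$, so some exponent divisible by $M$ gives a
new weight in $[1/(4m),1/(2m))$. This step strictly decreases the denominator.

The second case can occur only finitely often, and the first case cannot occur $4mM$
times in a row. Hence the process stops.
\end{proof}

The following lemma will separate the smallest weight from the others.
We write $[\gamma]$ for the basis element of a group ring that belongs to $\gamma$.

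\begin{lm}\label{gap}
Let $\Gamma$ be a group of positive rationals, let $0\ne\Delta\in\Z[\Gamma]$, and let $C>1$.
Some multiple of $\Delta$ in $\Z[\Gamma]$ has the form
$c[\gamma_0]+\sum_{\gamma>C\gamma_0}c_\gamma[\gamma]$ with $c>0$.
\end{lm}

\begin{proof}
Write $\Delta=[\gamma_0](c_0-\beta)$, where $c_0\ne0$ is an integer and $\beta$ is supported on
numbers greater than~$1$. Take $[\gamma_0](c_0^{\,t}-\beta^t)$ for a large even~$t$.
\end{proof}

\section{A Motivating Example}

The triple angle formula for the tangent can be written as
\begin{equation}\label{triple}
\kappa(3y)\,\kappa(\tfrac13+y)\,\kappa(\tfrac13-y)=-\kappa(y).
\end{equation}
Let $T$ be a large power of~$3$, and let $y$ run over the roughly $T/9$ fractions in
$(0,\frac16)$ with denominator exactly~$T$. For integers $c_y$ with $\sum c_y=0$, consider
$$
\Pi(\lambda)=\prod_y\left(
\frac{\varphi_{3y}(\lambda)\,\varphi_{1/3+y}(\lambda)\,\varphi_{1/3-y}(\lambda)}{\varphi_y(\lambda)}
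\right)^{c_y}.
$$
Equation~(\ref{triple}) and its Galois conjugates give $\Pi(\ell)=1$ for $\ell$ prime to~$6$.
Every weight in $\Pi$ has denominator $T$ or $T/3$. By equation~(\ref{values}), we have
$\Pi(\ell)=1$ for all even $\ell$ provided that two positive rational numbers, one for each
denominator, equal~$1$. These numbers involve only primes less than $T$, so this requirement
consists of $O(T/\log T)$ linear conditions on the $c_y$. There is therefore a nonzero solution.
The smallest $y$ with $c_y\ne0$ is not cancelled by any other weight.
The remaining values of $\ell$ are the odd multiples of~$3$, and by equation~(\ref{kill}) a
common summand $z^3$ takes care of them.

This relation has two defects. The summand $z^3$ limits the multiplicity to three, and
counting gives no control over the distance from the smallest weight to the next.
Lemmas~\ref{odd} and~\ref{even} remove these defects.

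\section{First Version of Main Result}

The first version of our result concerns the spectrum modulo~$2$.

\begin{thm}\label{main1}
For each $m\ge2$ there is an odd integer $M>1$ with the following property.
For all $C>1$ and $\varepsilon>0$ there are sums of chains $f_0$ and $g_0$, in the same number
of variables, and a rational number $0<q_*<\varepsilon$, such that:
\begin{enumerate}
\item $f_0$ and $g_0$ have multiplicity $m$, their weights lie in $\Z[1/(mM)]$,
and both have a summand $z^a$ with $a\ge3$ odd;
\item the spectra of $f_0$ and $g_0$ agree modulo~$2$;
\item $q_*$ is the leading weight of a summand of $f_0$, and every weight of $g_0$ exceeds $Cq_*$.
\end{enumerate}
\end{thm}

The first lemma deals with odd values of $\ell$, and the second with even values.
We call a positive integer {\it $M$-smooth\/} if all of its prime factors divide~$M$.

\begin{lm}\label{odd}
Let $M$ be odd with $\sum_{b\mid M}1/b>2m^2$, and let $C>1$.
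There are finitely many integers $n_i$ and functions $q_i(y)=a_i+b_iy$, for $i=0,1,\dots$, with
$a_i\in\Z[1/M]\cap[0,1/(2m))$ and with $b_i$ an $M$-smooth positive integer, such that:
\begin{enumerate}
\item $\prod_i\kappa(\ell q_i(y))^{n_i}=1$ identically in $y$, for every odd $\ell$ with $0<\ell<m$;
\item $a_0=0$ and $n_0>0$, and $b_i>Cb_0$ for every other $i$ with $a_i=0$.
\end{enumerate}
\end{lm}

\begin{proof}
Consider the functions $b(y+j/M)$, where $b\mid M$ and $j$ is an integer with
$0\le j<M/(2mb)$. Their number is at least $\sum_{b\mid M}M/(2mb)>mM$.
For a fixed $\ell$, set $Z=e(\ell y/2)$ and $\omega=e(\ell j/(2M))$. Then
$$
\kappa\bigl(\ell b(y+j/M)\bigr)=\frac{1+(\omega Z)^b}{1-(\omega Z)^b}.
$$
This rational function of $Z$ equals $1$ at $Z=0$, and all of its zeros and poles are
$2M$-th roots of unity. A product of integral powers of these functions is therefore
identically~$1$ once the exponents satisfy $2M$ homogeneous linear equations over~$\Z$.
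There are at most $m/2$ values of $\ell$, hence at most $mM$ equations in all, and so a
nonzero integral solution exists.

Let $j_0$ be the least $j$ that occurs in this solution, and replace $y$ by $y-j_0/M$.
Property~(1) persists, the constant terms remain in $[0,1/(2m))$, and now
$\Delta=\sum_{a_i=0}n_i[b_i]$ is nonzero.

Let $\Gamma$ be generated by the primes dividing $M$. The ring $\Z[\Gamma]$ acts on formal
sums $\sum n_i[q_i]$ through the substitutions $y\mapsto\gamma y$. This action preserves
property~(1), introduces no new constant terms, and acts on $\Delta$ by multiplication.
Lemma~\ref{gap} gives property~(2), after equal functions are collected.
A last substitution $y\mapsto M^ty$ makes all the slopes integral.
\end{proof}

\begin{lm}\label{even}
Let $M\ge2$, and let $\rho_1=0,\rho_2,\dots,\rho_J$ be distinct elements of $\Z[1/M]$, with $J\ge2$.
Let $C>1$, $\varepsilon>0$ and $t_0\ge1$. There are finitely many integers $c_\nu$ and rationals
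$y_\nu\in(0,\varepsilon)$, for $\nu=0,1,\dots$, such that:
\begin{enumerate}
\item all $y_\nu$ have the same denominator $T=M^t$ in lowest terms, with $t\ge t_0$;
\item $\sum_\nu c_\nu=0$, and $\prod_\nu(y_\nu-\rho_l)^{c_\nu}=1$ for $1\le l\le J$;
\item $c_0>0$, and $y_\nu>Cy_0$ for $\nu\ne0$.
\end{enumerate}
\end{lm}

\begin{proof}
We first solve the problem with affine functions of a variable $x$ in place of the $y_\nu$,
and then we specialize~$x$. For $j\ge2$ and rational $k>0$, consider the dilation
$$
y_{j,k}(x)=\rho_j+k(x-\rho_j).
$$
It takes the value $\rho_l$ at the point $w_{jl}(k)=\rho_j+(\rho_l-\rho_j)/k$.
\smallskip

{\it Step 1. The choice of dilations.}
For $j=2,\dots,J$ in turn we choose a prime $Q_j\nmid M$ and $J$ values of $k$.
Let $D_j=MQ_2\cdots Q_{j-1}$. Fix a rational $k^*>0$ that is a unit at every prime dividing
$D_j$ and satisfies
$$
0<\rho_j(1-k^*)<\varepsilon,\qquad w_{jl}(k^*)\ne0\ \text{ for all $l$.}
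$$
Suppose that $k$ is close to $k^*$ in $\R$ and in $\Q_p$ for all $p\mid D_j$.
Then $k$ has the same properties, and $w_{jl}(k)/w_{jl}(k^*)$ is positive and is a unit at
these primes. For every sufficiently large prime $Q_j$, there are $J$ distinct such numbers
$k_{j1},\dots,k_{jJ}$ of the form $u/Q_j$, with $u$ an integer prime to $Q_j$.
Indeed, $u$ need only lie in one residue class modulo a fixed power of $D_j$ and in an
interval of length proportional to $Q_j$.
We also take $Q_j$ so large that $\rho_j$, and all the numbers $w_{j'l}(k_{j'i})$ with $j'<j$,
are units at $Q_j$. Note that $w_{jl}(k_{ji})\equiv\rho_j\bmod Q_j$.

Let $D=MQ_2\cdots Q_J$. Let $\Gamma_j$ be the group of positive rationals that are units at
all primes dividing $D$ and are congruent to $1$ modulo $Q_j$. The group
$\Gamma=\bigcap_j\Gamma_j$ has finite index in each $\Gamma_j$. By construction,
$$
w_{jl}(k_{j1})/w_{jl}(k_{ji})\in\Gamma_j\quad\text{for all $i$ and $l$.}
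$$

{\it Step 2. An identity in $x$.}
Let $\mathcal F$ be the free abelian group on the affine functions $y(x)$ with rational
coefficients and positive slope. Let $[\gamma]$ act on it by $y(x)\mapsto y(\gamma x)$.
Define $\partial_l y$ to be the divisor $(w)$ on $\Q\setminus\{0\}$, where $y(w)=\rho_l$;
if $w=0$, set $\partial_ly=0$. Extend $\partial_l$ linearly to $\mathcal F$.
It is equivariant for the action $[\gamma](w)=(w/\gamma)$ on divisors.

Fix $j\ge2$. We have $\partial_l\,y_{j,k_{ji}}=W_{il}\cdot(w_{jl}(k_{j1}))$, where
$$
W_{il}=\bigl[\,w_{jl}(k_{j1})/w_{jl}(k_{ji})\,\bigr]\in\Z[\Gamma_j].
$$
The determinant $\Delta_j$ of the $J\times J$ matrix $W$ is nonzero. To see this, apply the
ring homomorphism $[\gamma]\mapsto\gamma$. Up to nonzero factors in its rows and columns,
$W$ becomes the Cauchy matrix
$$
\left(\frac1{\rho_jk_{ji}+\rho_l-\rho_j}\right)_{i,l},
$$
which is nonsingular. Since $w_{jj}(k)=\rho_j$, Cramer's rule gives a
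$\Z[\Gamma_j]$-linear combination $Y_j$ of the $y_{j,k_{ji}}$ with
$$
\partial_jY_j=\Delta_j\cdot(\rho_j),\qquad\partial_lY_j=0\ \text{ for $l\ne j$.}
$$
The domain $\Z[\Gamma_j]$ is integral over $\Z[\Gamma]$, so $\Delta_j$ divides a nonzero
element of $\Z[\Gamma]$. After multiplying each $Y_j$ by an element of $\Z[\Gamma_j]$,
we may assume that all the $\Delta_j$ equal one nonzero $\Delta\in\Z[\Gamma]$.

Let $\iota$ be the function $\iota(x)=x$, and set $Y=\Delta\iota-\sum_{j\ge2}Y_j$.
Since $\partial_1\iota=0$ and $\partial_l\iota=(\rho_l)$ for $l\ge2$, we have $\partial_lY=0$ for all~$l$.
If $Y$ is the formal sum of functions $y_\nu$ with coefficients $c_\nu$, this says that each
$$
F_l(x)=\prod_\nu(y_\nu(x)-\rho_l)^{c_\nu}
$$
is a constant times a power of $x$. Multiply $Y$ by $([\gamma]-1)^2$ for some
$1\ne\gamma\in\Gamma$. This replaces $F_l(x)$ by $F_l(\gamma^2x)F_l(x)/F_l(\gamma x)^2=1$,
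and it makes $\sum c_\nu=0$. Further multiplication by $\Z[\Gamma]$ preserves both facts.

The functions coming from the $Y_j$ have constant terms in $(0,\varepsilon)$. The remaining
part of $Y$ is $\Delta'\iota$ with $\Delta'\ne0$. By Lemma~\ref{gap}, we may assume that
$y_0(x)=\gamma_0x$ with $c_0>0$, and that every other $y_\nu$ without constant term has slope
greater than $C\gamma_0$.
\smallskip

{\it Step 3. Specialization.}
Each $y_\nu(x)$ is either $\gamma x$ with $\gamma\in\Gamma$, or
$\rho_j+k_{ji}(\gamma x-\rho_j)$ with $\gamma\in\Gamma_j$. The denominators of these finitely many
$\gamma$ are prime to~$D$. Choose a positive integer $s$ that is divisible by all of them, is prime
to $M$, and satisfies $s\equiv\rho_j\bmod Q_j$ for $j\ge2$.
Put $x=s/T$, where $T=M^t\equiv1\bmod Q_2\cdots Q_J$ and $t$ is large.

Then $\gamma x\in\Z[1/M]$, and $\gamma x\equiv\rho_j\bmod Q_j$ when $\gamma\in\Gamma_j$.
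Hence every $y_\nu(x)$ lies in $\Z[1/M]$. The slopes of the $y_\nu$ are units at the primes
dividing $M$, and their constant terms do not depend on $t$. So for large $t$ every $y_\nu(x)$
has denominator exactly $T$, and in particular differs from all the $\rho_l$.
This proves (1) and~(2). Finally, $x\to0$ as $t\to\infty$, which gives
$y_\nu(x)\in(0,\varepsilon)$ and~(3).
\end{proof}

{\it Proof of Theorem~\ref{main1}.}
The sum of the reciprocals of the odd integers diverges, so there is an odd $M$ with
$\sum_{b\mid M}1/b>2m^2$. Take $n_i$ and $q_i(y)=a_i+b_iy$ from Lemma~\ref{odd}.
Apply Lemma~\ref{even} to the set of all the numbers $-a_i/b_i$ and $(1-a_i)/b_i$,
which contains~$0$. Put
$$
q_{i\nu}=q_i(y_\nu),\qquad q_*=q_{00}=b_0y_0,\qquad
\Pi(\lambda)=\prod_{i,\nu}\varphi_{q_{i\nu}}(\lambda)^{n_ic_\nu}.
$$
We take the $y_\nu$ so small that $q_*<\varepsilon$, that all $q_{i\nu}$ lie in $(0,1/(2m))$,
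and that $Cq_*$ is less than $\delta=(4mM)^{-4}$ and less than every nonzero $a_i$.
Then $q_{i\nu}>Cq_*$ for $(i,\nu)\ne(0,0)$.
We take $t$ so large that $q_{i\nu}$ has denominator $T/b_i\ge m$.

Let $\ell$ be even, and fix $i$. The $q_{i\nu}$ have the same denominator, so the same line of
equation~(\ref{values}) applies to all $\nu$. The product
$\prod_\nu\varphi_{q_{i\nu}}(\ell)^{c_\nu}$ is therefore either $(-1)^{\sum c_\nu}$ or
$$
\prod_\nu\left(-\,\frac{y_\nu-(1-a_i)/b_i}{y_\nu+a_i/b_i}\right)^{c_\nu}.
$$
Both equal $1$ by Lemma~\ref{even}. Thus $\Pi(\ell)=1$.

Let $\ell$ be odd, and write $\ell=\ell_0\ell'$, where $\ell_0>0$ is $M$-smooth and $\ell'$ is
prime to $2M$. Suppose that $\ell_0<m$. Then no $\ell q_{i\nu}$ is an integer, and
$\Pi(\ell_0)=1$ by Lemma~\ref{odd}. The automorphism of $\Q(e(1/(2T)))$ that raises roots of unity
to the power $\ell'$ carries $\Pi(\ell_0)$ to $\Pi(\ell)$. So $\Pi(\ell)=1$ in this case as well.

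Now choose a chain with leading weight $q_{i\nu}$ by Lemma~\ref{chain}, for each pair $(i,\nu)$.
If $n_ic_\nu>0$, put $n_ic_\nu$ copies of the chain into $f_0$ and as many copies of its tail
into $g_0$. If $n_ic_\nu<0$, put $|n_ic_\nu|$ copies of the chain into $g_0$ and as many copies of
its tail into $f_0$. Add to both polynomials the summand $z^m$, and a summand $z^a$ for every
$M$-smooth $a$ with $m\le a\le mM$. There is at least one such $a$, and each is odd.

The numbers of variables differ by $\sum n_i\sum c_\nu=0$. All weights are at most $1/m$,
so all monomials have degree at least $m$, and the multiplicities are exactly $m$.
This proves~(1). Since $n_0c_0>0$, assertion~(3) holds by construction.

The tails contribute equally to both sides, so $\sigma_{f_0}=\Pi\,\sigma_{g_0}$.
Hence $\sigma_{f_0}(\ell)=\sigma_{g_0}(\ell)$ for even $\ell$, and for odd $\ell$ with $\ell_0<m$.
If $\ell$ is odd and $\ell_0\ge m$, then the least divisor $a$ of $\ell_0$ with $a\ge m$ is at
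most $mM$, and both sides vanish by equation~(\ref{kill}). This proves~(2). $\qed$

\section{Second Version of Main Result}

We now make the Seifert forms isomorphic over $\Z$. Two auxiliary variables place the
Milnor lattices in one genus of hermitian lattices. The remaining obstruction is a
determinant class in a finite group, as in Shimura's theory \cite{Sh}, and we remove it by
taking a Thom-Sebastiani power. The two auxiliary exponents must not spoil the bound on the
weights, so it matters that they depend only on the primes dividing the denominators.

\begin{lm}\label{integral}
Let $f_0$ and $g_0$ be sums of chains in the same number of variables, whose spectra agree
modulo~$2$, and which both have a summand $z^a$ with $a\ge3$ odd.
Let $d$ be a common denominator of their weights. Let $p_1\ne p_2$ be primes that are
congruent to $-1$ modulo $8p$ for every prime $p\mid d$. Then for some $N\ge5$ the polynomials
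$$
f_N=f_0^{\oplus N}\oplus(u^{p_1}+v^{p_2}),\qquad g_N=g_0^{\oplus N}\oplus(u^{p_1}+v^{p_2})
$$
have isomorphic Seifert forms over~$\Z$.
\end{lm}

\begin{proof}
For the moment let $N\ge1$ be arbitrary, and let $H$ and $H'$ be the Milnor lattices of
$f_N$ and $g_N$. The two spectra agree modulo~$2$, so $H$ and $H'$ are isomorphic
$\Z[h]$-modules by Theorems~\ref{Steen} and~\ref{HM}.

The eigenvalues of $u^{p_1}+v^{p_2}$ are the primitive $p_1p_2$-th roots of unity, and
$p_1p_2$ is prime to $d$. So $\Z[h]$ acts through
$$
R=\Z[\Z/d]\otimes\Z[\zeta_{p_1p_2}]\ \subset\ E=\prod_{d'\mid d}\Q(\zeta_{d'p_1p_2}).
$$
The maximal order $\OO$ of $E$ satisfies $d\OO\subset R$. No $d'p_1p_2$ is a prime power or
twice a prime power. Hence each factor of $E$ is a CM field that is unramified over its real
subfield at all finite primes, and $\det(1-h)=\pm1$.
It follows that $S$ is unimodular, and that a linear map commuting with $h$ preserves $S$ if
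and only if it preserves~$L$. We call such a bijection an {\it isometry.\/}

Write $S(x,y)=\Tr_{E/\Q}(\omega\langle x,y\rangle)$ with a hermitian form $\langle\ ,\ \rangle$ over $E$,
where $\omega=1$ if $S$ is symmetric and $\omega=h-h^{-1}$ otherwise.
Let $E^1$ be the torus over $\Q$ defined by $x\bar x=1$. An isometry of a space to itself has a
determinant in $E^1$, which we set equal to $1$ at factors of $E$ where the space is zero.
Let $\mathcal K\subset E^1(\Af)$ be the open subgroup of units of
$\OO\otimes\widehat\Z$ that have norm one and are congruent to $1$ modulo~$d$.
Neither $E^1$ nor $\mathcal K$ depends on~$N$.
\smallskip

{\it Step 1. For every prime $p$, the lattices $H_p$ and $H'_p$ are isometric. Moreover, every
element of $\mathcal K$ agrees with the determinant of an isometry of $H\otimes\widehat\Z$
at the factors of $E$ that occur in $H$.}

Suppose that $p\nmid d$. Then $R_p=\OO_p$. Since $S$ is unimodular, $H_p$ and $H'_p$ are
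modular hermitian lattices of scale $\omega^{-1}\mathfrak D^{-1}$, where $\mathfrak D$ is the different
of~$E$. This ideal is stable under conjugation, and the quadratic extensions are unramified, so
locally it has a real generator. After rescaling, both lattices are unimodular, and
they have orthonormal bases at each prime of the real subfields \cite{Ja}.
Their ranks agree, so they are isometric. Diagonal matrices supply all determinants that are
units of norm one.

Suppose that $p\mid d$. Since $-p_1\equiv1\bmod 8p$, the prime $p$ splits in
$\Q(\sqrt{-p_1})\subset\Q(\zeta_{p_1})$. So $R_p$ contains an idempotent $\epsilon$ with
$\epsilon+\bar\epsilon=1$. The summands $\epsilon H_p$ and $\bar\epsilon H_p$ are totally isotropic and
dual to each other, and likewise for $H'_p$. Every module isomorphism
$\epsilon H_p\to\epsilon H'_p$ therefore extends to an isometry, and such an isomorphism exists.
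In the same way, every module automorphism of $\epsilon H_p$ extends to an isometry of $H_p$.
The lattice $\widetilde H=\OO_p\,\epsilon H_p$ is free over each local factor of $\epsilon\OO_p$, and
$d\widetilde H\subset\epsilon H_p\subset\widetilde H$. Its diagonal automorphisms congruent to $1$
modulo $d$ preserve $\epsilon H_p$, and they have the required determinants.
\smallskip

{\it Step 2. The determinant is an $N$-th power.}

Let $A$, $B$ and $P$ be the Milnor lattices of $f_0$, $g_0$ and $u^{p_1}+v^{p_2}$.
Step~1 with $N=1$ gives an isometry $\psi:A\otimes P\to B\otimes P$ over $\widehat\Z$.
The signatures at all infinite places agree by Theorem~\ref{Steen}. Landherr's local-global
principle for hermitian forms \cite[Chapter~10]{Sch} then gives an isometry
$\theta:A\otimes P\to B\otimes P$ over~$\Q$.

For general $N$ and $0\le i\le N$, set $X_i=B^{\otimes i}\otimes A^{\otimes(N-i)}\otimes P$, with the
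tensor product monodromy and Seifert form. Thus $X_0=H$ and $X_N=H'$.
Applying $\psi$ or $\theta$ to the $i$-th factor and to $P$ gives isometries
$\psi_i,\theta_i:X_{i-1}\to X_i$, over $\widehat\Z$ and over $\Q$ respectively.
The adelic map $\theta_i^{-1}\psi_i$ is the tensor product of $\theta^{-1}\psi$ with the identity of
$B^{\otimes(i-1)}\otimes A^{\otimes(N-i)}$. Since $A\otimes\Q\cong B\otimes\Q$ as $\Q[h]$-modules,
its determinant $\tau\in E^1(\Af)$ does not depend on $i$.
So the composites $\Psi=\psi_N\cdots\psi_1$ and $\Theta=\theta_N\cdots\theta_1$ satisfy
$$
\det(\Theta^{-1}\Psi)=\tau^N.
$$

{\it Step 3. Strong approximation.}

The group $E^1(\Af)/E^1(\Q)\mathcal K$ is finite \cite[Theorem~5.1]{PR}.
Choose $N\ge5$ divisible by its order. Then $\tau^N\in E^1(\Q)\mathcal K$.
An orthogonal basis shows that rational isometries realize all rational determinants of norm
one at the factors that occur. Using this and Step~1, we may alter $\Theta$ and $\Psi$ so that
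$\Theta^{-1}\Psi\in\SU(\Af)$. Here $\SU$ is the product of the special unitary groups of the
nonzero components of $H\otimes\Q$.

The spectrum of $(z^a)^{\oplus N}$ is supported on the numbers $j/a$ with $N\le j\le N(a-1)$, and
all of them occur. Since $N\ge5$, they represent every class of $\frac1a\Z/2\Z$.
The set of classes modulo~$2$ that occur in the spectrum of $f_N$ is therefore stable under
translation by~$1$. By Theorem~\ref{Steen}, every nonzero component of $H\otimes\Q$ is indefinite.
Strong approximation \cite[Theorem~7.12]{PR} now says that $\SU(\Q)$ is dense in $\SU(\Af)$.

Write $\Theta^{-1}\Psi=\beta_1\beta_2$, where $\beta_1\in\SU(\Q)$ and $\beta_2$ stabilizes
$H\otimes\widehat\Z$. The rational isometry $\Theta\beta_1=\Psi\beta_2^{-1}$ maps
$H\otimes\widehat\Z$ onto $H'\otimes\widehat\Z$, and hence $H$ onto $H'$.
\end{proof}

The second version of our result concerns the topological type.

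\begin{thm}\label{main2}
Let $m\ge2$ and $C>1$. For every sufficiently large $n$ there are weighted homogeneous
polynomials $f$ and $g$ in $n$ variables, with isolated critical points of multiplicity $m$,
that have the same topological type and satisfy
$$
\Loj(f)>C\,\Loj(g).
$$
\end{thm}

\begin{proof}
Take $M$ from Theorem~\ref{main1}, and fix distinct primes $p_1,p_2\equiv-1\bmod 8mM$.
Apply Theorem~\ref{main1} with $\varepsilon=1/(Cp_1p_2)$. The weights of $f_0$ and $g_0$ have a
common denominator whose prime factors divide $mM$, so Lemma~\ref{integral} applies.
Let $f$ and $g$ be obtained from $f_N$ and $g_N$ by adding equally many summands $z^m$, so that
both have $n$ variables. Their Seifert forms are isomorphic, and by Theorem~\ref{DK} they have
the same topological type. Both have multiplicity~$m$, because $p_1,p_2>m$.

Every weight of $g$ exceeds $Cq_*$, and $q_*$ is the leading weight of a summand of~$f$.
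Lemma~\ref{loj} gives
$$
C\Loj(g)\le\frac1{q_*}-C<\frac1{q_*}-1\le\Loj(f).\qedhere
$$
\end{proof}

\section{Consequences}

\begin{cor}
Fix $m\ge2$. Among weighted homogeneous isolated singularities of multiplicity $m$, in
sufficiently many variables, none of the following is determined by the topological type:
the \L ojasiewicz exponent, the degree of $C^0$-sufficiency, the weights.
\end{cor}

\begin{proof}
Take $C=2$ in Theorem~\ref{main2}. Since $\Loj(g)\ge1$, we have $\Loj(f)>\Loj(g)+1$, so the integer
parts differ as well. The weight $q_*$ of $f$ is not a weight of~$g$.
\end{proof}

We end with two remarks on the scope of the theorem. The number of variables is very
large, and we have not estimated it. In particular, we say nothing about the Question for
general surface singularities in $\C^3$. Teissier also asked whether $\Loj$ is constant in a
family with constant Milnor number. Our homeomorphisms come from Theorem~\ref{DK} and not from
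a deformation, so they do not answer that question.

\end{document}
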